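\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\GG}{\mathbf G}

\title{The chromatic number of a random subgraph:\\ Bukh's problem up to a factor $2^{\log^* n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ have chromatic number $k$, and let $G_p$ keep each edge of $G$ independently with probability $p$. Bukh asked whether $\E\chi(G_{1/2})=\Omega(k/\log k)$. The best general lower bounds have been $\sqrt k$ and $\Omega(k/\log n)$, where $n$ is the number of vertices. We prove
\[
\E\chi(G_{1/2})\ \ge\ \frac{c\,k}{2^{\log^* d}\,\log k},
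\]
where $d<n$ is the degeneracy of $G$. We also show that the answer to Bukh's question is positive whenever $d$ is at most a tower of exponentials of fixed height in $k$. With no restriction on $G$, we prove $\E\chi(G_p)\ge c\sqrt{pk/\log(2/p)}$ for every $p$. The previous bound was $k^{1/\lceil 1/p\rceil}$, and this solves a problem of Bukh, Krivelevich and Narayanan.
\end{abstract}

\section{Introduction}

All graphs are finite and logarithms are natural. Bollob\'as \cite{Bol} and {\L}uczak \cite{Luc} showed that $\chi((K_k)_p)$ typically has order $pk/\log(pk)$ when $p\le1/2$ and $pk\to\infty$. Bukh asked whether, for $p=1/2$, every $k$-chromatic graph does essentially as well as the clique (see \cite[Problem 1.1]{BKN}):
\begin{equation}\label{eq:bukh}
\text{is }\ \E\chi(G_{1/2})=\Omega(k/\log k)\ \text{ for every graph $G$ with $\chi(G)=k$?}
\end{equation}
Isaev and Kang \cite{IK} deduced this for blow-ups of a fixed graph from their theorem on the stochastic block model, and asked for further classes of graphs.

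\paragraph{Previous results.}
The state of the art is surveyed by Bukh, Krivelevich and Narayanan \cite{BKN}. Two bounds are known for general graphs.
\begin{itemize}
\item Splitting the edges at random into $r$ parts and taking a product colouring gives $\E\chi(G_{1/r})\ge k^{1/r}$. Hence $\E\chi(G_p)\ge k^{1/\lceil1/p\rceil}$. Section 5 of \cite{BKN} asks for any bound on $\E\chi(G_{0.499})$ that is asymptotically better than $k^{1/3}$.
\item An argument of Alon, Krivelevich and Sudakov \cite{AKS} gives $\chi(G_p)\ge pk/(2\log n)$ with high probability, where $n=|V(G)|$. This gives \eqref{eq:bukh} when $n\le k^{O(1)}$, and says nothing when $n\ge e^k$.
\end{itemize}
Other results replace $k$ by a parameter that can be much smaller. Shinkar \cite{Shi} used $n/\alpha(G)$, Berkowitz et al.\ \cite{Ber} used a spectral bound, and Mohar and Wu \cite{MW} proved the analogue of \eqref{eq:bukh} for the fractional chromatic number.

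\paragraph{New results.}
Put $\exp_0(x)=x$ and $\exp_{h+1}(x)=e^{\exp_h(x)}$, and let $\log^*x$ be the least $h$ with $\exp_h(1)\ge x$. The \emph{degeneracy} of $G$ is the largest minimum degree of a subgraph. The letters $c,C$ denote positive absolute constants, which may change from line to line.

\begin{theorem}\label{thm:main}
Let $\chi(G)=k$, let $0<p<1$ with $pk\ge2$, and let $h\ge0$ be an integer such that $G$ has degeneracy at most $\exp_h(pk)$. Then, with probability at least $1-1/(pk)$,
\[
\chi(G_p)\ \ge\ c\,2^{-h}\,\frac{pk}{\log(pk)}.
\]
\end{theorem}

For fixed $h$, the clique shows that this is optimal up to a constant throughout the range $2/k\le p\le1/2$. Taking $p=1/2$ gives the following.

\begin{corollary}
Every graph $G$ with chromatic number $k\ge2$ and degeneracy $d$ satisfies
\[
\E\chi(G_{1/2})\ \ge\ \frac{c\,k}{2^{\log^*d}\log k}.
\]
For each fixed $h$, the bound \eqref{eq:bukh} holds for all graphs with $d\le\exp_h(k)$.
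\end{corollary}

For example, \eqref{eq:bukh} holds for all graphs with at most $2^{2^{2^k}}$ vertices, and for graphs of any order whose maximum degree is at most this number.

Our second theorem involves neither the order nor the degeneracy.

\begin{theorem}\label{thm:sqrt}
Let $\chi(G)=k$ and $0<p<1$. For every integer $t$ with $1\le t\le c\sqrt{pk/\log(2/p)}$, we have $\PP(\chi(G_p)\le t)\le e^{-cpk/t}$. Consequently
\[
\E\chi(G_p)\ \ge\ c\sqrt{\frac{pk}{\log(2/p)}}.
\]
\end{theorem}

Thus $\E\chi(G_p)=\Omega(\sqrt k)$ for every fixed $p>0$, which solves the problem from \cite{BKN} quoted above. Moreover, $\chi(G_p)\to\infty$ in probability as soon as $p\gg(\log k)/k$. The product argument needs $p\gg1/\log k$, and for cliques $p\gg1/k$ is necessary.

The method also applies to an arbitrary random graph $\GG$ on a vertex set $V$ whose edges appear independently with probabilities $p_{uv}\in[0,1)$. Put
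\begin{equation}\label{eq:w}
q_{uv}=\log\frac1{1-p_{uv}},\qquad
w(S)=\max_{\emptyset\ne T\subseteq S}\frac{2}{|T|}\sum_{\{u,v\}\subseteq T}q_{uv},\qquad
W=\min_{\mathcal P}\sum_{S\in\mathcal P}\bigl(1+w(S)\bigr),
\end{equation}
where $w(\emptyset)=0$ and $\mathcal P$ ranges over the partitions of $V$. The quantity $W$ is a block-free version of the parameter $w_*$ of Isaev and Kang.

\begin{theorem}\label{thm:inhom}
If $W\ge2$ and $|V|\le\exp_h(W)$, then $\chi(\GG)\ge c\,2^{-h}W/\log W$ with probability at least $1-1/W$.
\end{theorem}

Unlike the result of \cite{IK}, this does not give a sharp constant, but it assumes nothing about the edge probabilities.

We do not settle \eqref{eq:bukh} in full. It remains open for graphs whose degeneracy exceeds every tower of fixed height in $k$. Section~\ref{sec:limit} explains where our method stops.

\paragraph{The method.}
A random set $B\subseteq V$ is \emph{$\theta$-spread} if $\PP(T\subseteq B)\le\theta^{|T|}$ for all $T\subseteq V$. Suppose that $G_p$ is often $t$-colourable. We colour $G$ in three steps.
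\begin{enumerate}
\item Regard a $t$-colouring of $G_p$ as an improper colouring of $G$. Outside a spread set of vertices, its monochromatic edges form an $O(p^{-1}\log t)$-degenerate graph (Section~\ref{sec:budget}).
\item Two copies of a $\theta$-spread set can be coupled so that their intersection is $\exp(-\theta^{-1/5})$-spread (Section~\ref{sec:boost}). So doubling the number of colours makes the uncoloured set exponentially more spread.
\item A subgraph that is sufficiently spread compared with its density is $2t$-colourable with positive probability (Section~\ref{sec:fourier}).
\end{enumerate}
Steps 1 and 2 are the main new ingredients. Step 3 adapts the Fourier identity behind Li's proof \cite{Li} of Talagrand's fractional convexity conjecture. Step 2 uses two other recent tools from that area: the thinning theorem of Fang and Wang \cite{FW}, and the log-concave couplings of Hua, Song and Tudose \cite{HST}. We prove the versions that we need.

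\paragraph{Notation.}
For a vector $y$, write $y(T)=\sum_{v\in T}y_v$. Let $e_F(T)$ be the number of edges of $F$ inside $T$, and let $H$ denote Shannon entropy. Let $\mu_p$ be the product measure of density $p$ on the subsets of a finite set. The functions
\[
\phi^p_A(x)=\prod_{i\in A}\frac{x_i-p}{\sqrt{p(1-p)}}
\]
form an orthonormal basis of $L^2(\mu_p)$.

\section{Charging monochromatic edges to vertices}\label{sec:budget}

We first bound the entropy of a chain of random sets using independent exponential variables. The lemma is in the spirit of the Gumbel perturbation bounds of Hazan and Jaakkola \cite{HJ}.

\begin{lemma}\label{lem:entropy}
Let $\emptyset=S_0\subseteq S_1\subseteq\dots\subseteq S_J$ be random subsets of a finite set $V$. Put $\xi_v=2^{-j}$ if $v\in S_j\setminus S_{j-1}$, and $\xi_v=0$ if $v\notin S_J$. The chain can be coupled with independent exponential variables $(\gamma_v)_{v\in V}$ of mean $1$ so that
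\[
\sum_{j=1}^J2^{-j}H(S_j)\ \le\ 2\,\E\sum_v\xi_v(\gamma_v+2).
\]
\end{lemma}

\begin{proof}
Go through the pairs $(j,v)$ in lexicographic order. At step $(j,v)$, reveal whether $v$ \emph{enters}, meaning that $v\in S_j\setminus S_{j-1}$. Let $r_{j,v}$ be the conditional probability of this given the previous steps. It is zero if $v$ has already entered.

We generate this process from independent uniform variables $U_v\in(0,1]$. Put
\[
u_{0,v}=0,\qquad u_{j,v}=u_{j-1,v}+(1-u_{j-1,v})\,r_{j,v},
\]
and let $v$ enter at step $(j,v)$ if $u_{j-1,v}<U_v\le u_{j,v}$. Each history before this step corresponds to a product of intervals for the uniform variables. If $v$ has not yet entered, its interval is $(u_{j-1,v},1]$. So $v$ enters with conditional probability $r_{j,v}$, and the chain has the correct law. Put $\gamma_v=\log(1/U_v)$.

A Bernoulli variable with mean $r$ has entropy at most $r\log(e/r)$. Since $\log(ex)\le x$, this is at most $r\log(1/u)+u$ for every $u>0$. Note that $u_{j,v}>0$ whenever $r_{j,v}>0$, and read $r\log(1/u)$ as zero when $r=0$. The chain rule and the bound $\sum_{i\ge j}2^{-i}\le2\cdot2^{-j}$ give
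\[
\sum_j2^{-j}H(S_j)\ \le\ 2\sum_v\sum_j2^{-j}\,\E\Bigl[r_{j,v}\log\frac1{u_{j,v}}+u_{j,v}\Bigr].
\]

The number $u_{j,v}$ is determined before step $(j,v)$, and $\log(1/u_{j,v})\le\gamma_v$ if $v$ enters at that step. Hence
\[
\sum_j2^{-j}\,\E\Bigl[r_{j,v}\log\frac1{u_{j,v}}\Bigr]
=\sum_j2^{-j}\,\E\Bigl[\one_{\{v\in S_j\setminus S_{j-1}\}}\log\frac1{u_{j,v}}\Bigr]
\le\E[\xi_v\gamma_v].
\]
Also $u_{j,v}\le\sum_{i\le j}r_{i,v}$, so
$\sum_j2^{-j}\E u_{j,v}\le2\sum_i2^{-i}\E r_{i,v}=2\E\xi_v$.
\end{proof}

The next lemma turns a bound for each fixed set $T$ into a bound for all sets at once, with no loss depending on $|V|$.

\begin{lemma}\label{lem:budget}
Let $m_{uv}\ge0$ be random weights on the unordered pairs of $V$, defined on a finite probability space $\Omega$. Put $m(T)=\sum_{\{u,v\}\subseteq T}m_{uv}$. Suppose that $a\ge0$ and $\E e^{m(T)}\le e^{a|T|}$ for every $T\subseteq V$. Then there are random variables $y_v\ge0$ on $\Omega$ such that, for every $T\subseteq V$,
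\begin{align}
m(T)&\le4\sum_{v\in T}(y_v+a+2)\quad\text{for every outcome},\label{eq:dom}\\
\E e^{y(T)/2}&\le2^{|T|}.\label{eq:mgf}
\end{align}
\end{lemma}

\begin{proof}
Assume that every outcome has positive probability. Let $\mathcal Y\subseteq\mathbb R^{\Omega\times V}$ be the set of nonnegative random vectors satisfying \eqref{eq:mgf} for all $T$. Let $\mathcal X$ be the set of random vectors $x$ obtained as follows: for each outcome, split each weight $m_{uv}$ into nonnegative shares for $u$ and $v$, and let $x_v$ be the total received by $v$. Both sets are nonempty, convex and compact. Every $x\in\mathcal X$ satisfies $m(T)\le x(T)$. So it suffices to find $x\in\mathcal X$ and $y\in\mathcal Y$ with $x_v\le4(y_v+a+2)$ for all $v$ and all outcomes.

Suppose there is no such pair. Then the compact convex set of vectors $(4(y_v+a+2)-x_v)_v$ is strictly separated from the nonnegative orthant. This gives random variables $\zeta_v\ge0$ on $\Omega$ with
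\begin{equation}\label{eq:sep}
\E\sum_v\zeta_vx_v\ >\ 4\,\E\sum_v\zeta_v(y_v+a+2)\qquad\text{for all }x\in\mathcal X,\ y\in\mathcal Y.
\end{equation}
Rescale so that $\zeta_v\le1/2$ always. Let $\xi_v$ be $\zeta_v$ rounded up to a power of two, with $\xi_v=0$ if $\zeta_v=0$. Thus $\zeta_v\le\xi_v\le2\zeta_v$. Put $S_j=\{v:\xi_v\ge2^{-j}\}$ for $1\le j\le J$, where $2^{-J}$ is the least positive value taken by any $\xi_v$.

Choose $x$ by giving each weight $m_{uv}$ entirely to an endpoint with the smaller value of $\zeta$. Then
\begin{equation}\label{eq:levels}
\sum_v\zeta_vx_v=\sum_{\{u,v\}}m_{uv}\min(\zeta_u,\zeta_v)\le\sum_j2^{-j}m(S_j).
\end{equation}

Let $S$ be any random set on $\Omega$, with law $\pi$. Then
\[
\E\bigl[\pi(S)e^{m(S)-a|S|}\bigr]\le\sum_T\pi(T)\,\E e^{m(T)-a|T|}\le1.
\]
By Jensen's inequality, $\E m(S)\le H(S)+a\E|S|$. Apply this to each $S_j$ in \eqref{eq:levels}. Since $\sum_j2^{-j}|S_j|\le2\sum_v\xi_v$, Lemma~\ref{lem:entropy} gives
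\[
\E\sum_v\zeta_vx_v\ \le\ 2\,\E\sum_v\xi_v(\gamma_v+a+2).
\]

Now put $y_v=\E[\gamma_v\mid S_1,\dots,S_J]$. This is a function of the chain, and hence a random variable on $\Omega$. Jensen's inequality gives $\E e^{y(T)/2}\le\E e^{\gamma(T)/2}=2^{|T|}$, so $y\in\mathcal Y$. Since $\xi_v$ is also a function of the chain,
\[
\E\sum_v\zeta_vx_v\le2\,\E\sum_v\xi_v(y_v+a+2)\le4\,\E\sum_v\zeta_v(y_v+a+2).
\]
This contradicts \eqref{eq:sep}.
\end{proof}

\begin{lemma}\label{lem:first}
Let $\GG$ have independent edges, with $q_{uv}$ as in \eqref{eq:w}. Suppose that $\PP(\chi(\GG)\le t)\ge\delta>0$ for an integer $t\ge1$, and let $L\ge\log(t/\delta)+2$. Then there are a random map $\sigma:V\to[t]$ and random variables $y_v\ge0$ satisfying \eqref{eq:mgf} such that, with
\[
m_{uv}=q_{uv}\one_{\{\sigma(u)=\sigma(v)\}}\qquad\text{and}\qquad B=\{v:y_v\ge L\},
\]
the following hold.
\begin{enumerate}
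\item[(a)] The set $B$ is $2e^{-L/2}$-spread.
\item[(b)] For every outcome and every $T\subseteq V\setminus B$, we have $m(T)\le8L|T|$.
\item[(c)] For every outcome and every $T\subseteq B$, we have $m(T)\le8y(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $\chi(\GG)\le t$, and let $\sigma$ be a proper $t$-colouring of $\GG$, chosen by a fixed rule. Consider a fixed colouring of a nonempty set $T$ whose monochromatic pairs have total $q$-weight $b$. It is proper for the unconditioned graph $\GG[T]$ with probability $e^{-b}$. So it equals $\sigma|_T$ with conditional probability at most $e^{-b}/\delta$. Summing over the colourings of $T$ gives
\[
\E e^{m(T)}\le t^{|T|}/\delta\le(t/\delta)^{|T|}.
\]
Apply Lemma~\ref{lem:budget} with $a=\log(t/\delta)$. Markov's inequality and \eqref{eq:mgf} give (a). Since $a+2\le L$, inequality \eqref{eq:dom} gives (b) and (c).
\end{proof}

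\section{Colouring a spread subgraph}\label{sec:fourier}

The next lemma is a version of Li's argument \cite{Li} in which the Fourier coefficients are grouped by vertex set. The grouping produces a cover of the vertices by two $t$-colourable sets, and hence $2t$ colours. A cover of the edges would only give $t^2$.

\begin{lemma}\label{lem:fourier}
Suppose that $\PP(\chi(G_p)\le t)\ge\delta>0$. Let $F$ be a random subgraph of $G$, with any distribution, such that
\begin{equation}\label{eq:cheap}
\E\bigl[\one_{\{T\subseteq V(F)\}}\,p^{-e_F(T)}\bigr]\le\delta
\qquad\text{for every nonempty }T\subseteq V(G).
\end{equation}
Then $\chi(F)\le2t$ with positive probability.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the family of $t$-colourable subsets of $E(G)$, and write
\[
f=\one_{\mathcal D}/\mu_p(\mathcal D)=\sum_{A\subseteq E(G)}\hat f(A)\phi^p_A.
\]
Then $\hat f(\emptyset)=1$ and $\sum_A\hat f(A)^2=1/\mu_p(\mathcal D)\le1/\delta$. Let $V(A)$ be the set of endpoints of the edges in $A$, and put $\lambda_T=\sum_{A:V(A)=T}\hat f(A)^2$. Thus $\sum_{T\ne\emptyset}\lambda_T<1/\delta$.

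Fix a subgraph $F$ with $\chi(F)>2t$, and write $X=V(F)$ and $\rho=\sqrt{(1-p)/p}$. For $U\subseteq X$ define
\[
g(U)=\E f\bigl(E(G_p)\cup E(F[U])\bigr).
\]
Under this expectation, $\phi_A^p$ has mean $\rho^{|A|}$ if $A\subseteq E(F[U])$, and mean zero otherwise. Therefore
\[
g(U)=\sum_{T\subseteq U}b_T,\qquad\text{where}\quad
b_T=\sum_{A\subseteq E(F):\,V(A)=T}\hat f(A)\rho^{|A|}.
\]
We have $b_\emptyset=1$. By Cauchy--Schwarz,
\begin{equation}\label{eq:bT}
b_T^2\le\lambda_T(1+\rho^2)^{e_F(T)}=\lambda_T\,p^{-e_F(T)}.
\end{equation}

If $U\cup U'=X$, then at least one of $F[U]$ and $F[U']$ is not $t$-colourable, so $g(U)g(U')=0$. Hence
\begin{equation}\label{eq:identity}
0=\sum_{(U,U'):\,U\cup U'=X}(-1)^{|U\cap U'|}g(U)g(U')=\sum_{T\subseteq X}(-1)^{|T|}b_T^2.
\end{equation}
To check the second equality, note that the coefficient of $b_Tb_{T'}$ factors over the vertices of $X$. A vertex lies in $U$ only, in $U'$ only, or in both, with signs $+,+,-$ respectively. Its factor is $1+1-1=1$ if it lies in neither $T$ nor $T'$. The factor is $1-1=0$ if it lies in exactly one of them, and $-1$ if it lies in both.

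By \eqref{eq:bT} and \eqref{eq:identity}, every subgraph $F$ with $\chi(F)>2t$ satisfies
\[
\sum_{\emptyset\ne T\subseteq V(F)}\lambda_T\,p^{-e_F(T)}\ge1.
\]
For the random $F$ of the statement, the left side has expectation at most $\delta\sum_{T\ne\emptyset}\lambda_T<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sqrt}]
Let $\delta=\PP(\chi(G_p)\le t)$, which we may assume is positive. Apply Lemma~\ref{lem:first} to $G_p$ with $L=4\log(2t/\delta)$. Let $M$ be the spanning subgraph of $G$ formed by the edges that are monochromatic under $\sigma$. The product of $\sigma$ with a proper colouring of $M$ is a proper colouring of $G$. So $k\le t\chi(M)$ for every outcome.

Since $\log\frac1{1-p}\ge p$, we have $m(T)\ge p\,e_M(T)$. By part (b), the graph $M-B$ has degeneracy at most $16L/p$. Hence $\chi(M-B)\le1+16L/p$.

By part (c), every nonempty $T\subseteq B$ contains a vertex $v$ of degree at most $16y_v/p$ in $M[T]$. Remove such vertices one by one and reverse the order. This orders $B$ so that each $v$ has at most $16y_v/p$ earlier neighbours in $M$. Put
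\[
s=\lceil64p^{-1}\log(1/p)\rceil.
\]
Following the order, place each vertex of $B$ in one of $s$ parts, choosing a part that contains the fewest of its earlier neighbours. Let $F$ have vertex set $B$, and let its edges be the edges of $M$ that lie within a part.

For $T\subseteq B$ we have $e_F(T)\le16y(T)/(ps)$ and $y(T)\ge L|T|$. Therefore
\[
p^{-e_F(T)}\le e^{y(T)/4}\le e^{-L|T|/4}e^{y(T)/2}.
\]
By \eqref{eq:mgf}, the left side of \eqref{eq:cheap} is at most $(2e^{-L/4})^{|T|}=(\delta/t)^{|T|}\le\delta$. Lemma~\ref{lem:fourier} gives an outcome with $\chi(F)\le2t$. Using a separate palette on each part gives $\chi(M[B])\le2st$ for this outcome. Thus
\[
k\le t\Bigl(1+\frac{16L}p+2st\Bigr)\le\frac{Ct}{p}\Bigl(\log\frac1\delta+t\log\frac2p\Bigr).
\]
If $Ct^2\log(2/p)\le pk/2$, it follows that $\log(1/\delta)\ge pk/(2Ct)$. This is the tail bound.

For the expectation, put $x=\sqrt{pk/(2C\log(2/p))}$. If $x<1$, then $\chi(G_p)>x$ always. Otherwise take $t=\lfloor x\rfloor$. Then $pk/(2Ct)\ge\log2$, so $\chi(G_p)>x$ with probability at least $1/2$.
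\end{proof}

\section{Making two spread sets almost disjoint}\label{sec:boost}

Two independent copies of a $\theta$-spread set have a $\theta^2$-spread intersection. A suitable coupling does exponentially better.

\begin{proposition}\label{prop:boost}
There is an absolute constant $z_0\ge2$ with the following property. If $z\ge z_0$ and $B$ is a $z^{-5}$-spread subset of a finite set $V$, then there is a coupling $(B',B'')$ of two copies of $B$ such that $B'\cap B''$ is $e^{-5z}$-spread.
\end{proposition}

We will couple $B$ with independent variables $\tau_v$ whose conditional means are small on $B$. We then make the conditional law log-concave, which turns small means into joint exponential tail bounds.

The first lemma is a form of the thinning theorem of Fang and Wang \cite{FW}. The second-moment proof is of the kind used by Park and Talagrand \cite{PT}.

\begin{lemma}\label{lem:thin}
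Let $0<\eta<1$ and let $B$ be $\eta^2$-spread. Obtain $B^-$ by deleting each element of $B$ independently with probability $\eta$. Then $B^-$ can be coupled with $R\sim\mu_\eta$ so that $B^-\subseteq R$.
\end{lemma}

\begin{proof}
By Strassen's theorem on stochastic domination, it suffices to show that $\PP(B^-\in\mathcal D)\ge\mu_\eta(\mathcal D)$ for every nonempty family $\mathcal D$ closed under taking subsets. Write
\[
f=\one_{\mathcal D}/\mu_\eta(\mathcal D)=\sum_T\hat f(T)\phi^\eta_T,
\]
and regard $f$ as a multilinear polynomial on $\mathbb R^V$. Put $\kappa=(1-\eta)/\eta$. For $K\subseteq B$ define
\[
g_B(K)=\sum_{T\subseteq B}\hat f(T)\,\kappa^{|T|}\phi_T^{1-\eta}(\one_K).
\]

The functions $\kappa\phi^{1-\eta}_{\{v\}}$ and $\phi^\eta_{\{v\}}$ agree at $x_v=1$. Hence $g_B(K)=f(x)$ for a point $x\in\mathbb R^V$ with $x_v=1$ on $K$ and $x_v=\eta$ outside $B$. If $K\notin\mathcal D$, then $f$ vanishes at all $0/1$ points that equal $1$ on $K$. By multilinearity it vanishes at all real points that equal $1$ on $K$. So $g_B(K)=0$ whenever $K\notin\mathcal D$.

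Given $B$, the set $B^-$ has law $\mu_{1-\eta}$ on the subsets of $B$. By orthonormality, $\E g_B(B^-)=1$ and
\[
\E g_B(B^-)^2=\sum_T\PP(T\subseteq B)\,\kappa^{2|T|}\hat f(T)^2\le\sum_T\hat f(T)^2=\frac1{\mu_\eta(\mathcal D)}.
\]
Cauchy--Schwarz now gives $\PP(B^-\in\mathcal D)\ge\PP(g_B(B^-)\ne0)\ge\mu_\eta(\mathcal D)$.
\end{proof}

The second lemma and its proof are due to Hua, Song and Tudose \cite{HST}.

\begin{lemma}\label{lem:lc}
Let $B$ take finitely many values. Let $\tau$ be a random vector, defined jointly with $B$, that has a density on $(0,1)^V$. Let $0<\varepsilon<1$. There is another coupling of $B$ and $\tau$ in which, for each value $b$ of $B$:
\begin{itemize}
\item $\PP(B=b\mid\tau=x)$ is a log-concave function of $x$;
\item the conditional mean of $\tau$ given $B=b$ is $(1-\varepsilon)\E_{\rm old}[\tau\mid B=b]+\varepsilon\E\tau$, where $\E_{\rm old}$ refers to the original coupling.
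\end{itemize}
\end{lemma}

\begin{proof}
Let $b$ range over the values of positive probability, and put
\[
\pi_b(x)=(1-\varepsilon)\PP_{\rm old}(B=b\mid\tau=x)+\varepsilon\PP(B=b).
\]
These conditional probabilities define a coupling with the required marginals and conditional means. They are all at least some $\beta>0$.

For a tuple $\ell=(\ell_b)$ of affine functions on $\mathbb R^V$, define
\[
\Lambda(\ell)=\E\Bigl[\log\sum_be^{\ell_b(\tau)}-\sum_b\pi_b(\tau)\ell_b(\tau)\Bigr].
\]
Adding the same affine function to every $\ell_b$ leaves $\Lambda$ unchanged, so we may normalise one $\ell_b$ to be zero. The integrand is then at least
\[
\beta\bigl(\max_b\ell_b(\tau)-\min_b\ell_b(\tau)\bigr)\ge\beta\max_b|\ell_b(\tau)|.
\]
Since $\tau$ has a density, $\E\max_b|\ell_b(\tau)|$ is a norm on the finite-dimensional space of tuples. Hence $\Lambda$ attains a global minimum.

At a minimiser put $\pi_b^*=e^{\ell_b}/\sum_{b'}e^{\ell_{b'}}$. Differentiating $\Lambda$ gives $\E[\pi^*_b(\tau)u(\tau)]=\E[\pi_b(\tau)u(\tau)]$ for every $b$ and every affine function $u$. So $\pi^*$ defines a coupling with the same marginals and conditional means as $\pi$. Each $\pi_b^*$ is log-concave because $\log\sum_be^{\ell_b}$ is convex.
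\end{proof}

In the third lemma, the factor $\prod_vx_v$ in the density is what makes the exponent proportional to $|T|$.

\begin{lemma}\label{lem:tail}
Let $\tau$ have density $\varrho(x)=\psi(x)\prod_{v\in V}x_v$ on $(0,1)^V$, where $\psi$ is log-concave. Let $r\ge512$ and $T\subseteq V$, and suppose that $\E\tau_v\le1/(8r)$ for all $v\in T$. Then
\[
\PP(\tau_v\ge1/2\text{ for all }v\in T)\le2^{-r|T|/32}.
\]
\end{lemma}

\begin{proof}
Assume that $T\ne\emptyset$, and define two subsets of $(0,1)^V$:
\[
A=\{x:x(T)\le|T|/(4r)\},\qquad A'=\{x:x_v\ge1/2\text{ for all }v\in T\}.
\]
By Markov's inequality, $\PP(\tau\in A)\ge1/2$. Let $x\in A$ and $x'\in A'$. At least half of the vertices $v\in T$ have $x_v\le1/(2r)$, and for these $x'_v/x_v\ge r$.

Put $\alpha=32/r$ and $D(u)=(1-\alpha+\alpha u)/u^\alpha$. Then $D\ge1$ on $(0,\infty)$, and $D$ is increasing on $[1,\infty)$. Also $D(r)\ge32/r^{32/r}\ge16$. By the log-concavity of $\psi$,
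\[
\varrho\bigl((1-\alpha)x+\alpha x'\bigr)
\ge\varrho(x)^{1-\alpha}\varrho(x')^\alpha\prod_{v\in V}D(x'_v/x_v)
\ge4^{|T|}\varrho(x)^{1-\alpha}\varrho(x')^\alpha.
\]

The Pr\'ekopa--Leindler inequality says that if nonnegative measurable functions satisfy $f_2((1-\alpha)x+\alpha x')\ge f_0(x)^{1-\alpha}f_1(x')^\alpha$ for all $x,x'$, then $\int f_2\ge(\int f_0)^{1-\alpha}(\int f_1)^\alpha$. Apply it with $f_0=\varrho\one_A$, $f_1=\varrho\one_{A'}$ and $f_2=4^{-|T|}\varrho$. We obtain
\[
\PP(\tau\in A')^\alpha\le2\cdot4^{-|T|}\le2^{-|T|}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:boost}]
Put $\varepsilon=z^{-5/4}$ and $\eta=\varepsilon^2$, so that $B$ is $\eta^2$-spread. By Lemma~\ref{lem:thin}, we can couple $(B,B^-)$ with independent uniform variables $U_v\in(0,1)$ so that $U_v\le\eta$ for all $v\in B^-$. The vector $\tau=(\sqrt{U_v})_{v\in V}$ has density $\prod_v2x_v$. For each value $b$ of $B$ and each $v\in b$,
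\[
\E[\tau_v\mid B=b]\le\sqrt\eta+\PP(v\notin B^-\mid B=b)=\varepsilon+\eta\le2\varepsilon.
\]

Pass to the coupling of Lemma~\ref{lem:lc}, keeping the relation $U_v=\tau_v^2$. Given $B=b$, the vector $\tau$ now has a density of the form required in Lemma~\ref{lem:tail}, and $\E[\tau_v\mid B=b]\le3\varepsilon$ for $v\in b$. Put $r=1/(24\varepsilon)=z^{5/4}/24$, which is at least $512$ if $z_0$ is large. Since $U_v\ge1/2$ implies $\tau_v\ge1/2$, Lemma~\ref{lem:tail} gives
\begin{equation}\label{eq:half}
\PP(T\subseteq B\text{ and }U_v\ge1/2\text{ for all }v\in T)\le2^{-r|T|/32}
\qquad\text{for every }T\subseteq V.
\end{equation}

The vector $1-U$ has the same law as $U$. So we can construct $B'$ and $B''$ such that both $(B',U)$ and $(B'',1-U)$ have the law of $(B,U)$. Let $T$ be nonempty. There is always a subset $T'\subseteq T$ with $|T'|\ge|T|/2$ such that either $U_v\ge1/2$ throughout $T'$ or $1-U_v\ge1/2$ throughout $T'$. Applying \eqref{eq:half} to each possible $T'$ gives
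\[
\PP(T\subseteq B'\cap B'')\le2\cdot2^{|T|}\,2^{-r|T|/64}\le\bigl(4\cdot2^{-r/64}\bigr)^{|T|}.
\]
Since $r=z^{5/4}/24$, this is at most $e^{-5z|T|}$ if $z_0$ is large.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:inhom}}

\begin{proposition}\label{prop:iterate}
Let $\GG$ have independent edges, with $w$ as in \eqref{eq:w}. Suppose that $\PP(\chi(\GG)\le t)\ge\delta>0$ for an integer $t\ge1$. For every integer $j\ge0$ there is a random set $B_j\subseteq V$ such that:
\begin{itemize}
\item $B_j$ is $(\exp_j(2t/\delta))^{-5}$-spread;
\item for every outcome, $V\setminus B_j$ can be partitioned into at most $2^jt$ sets $S$ with $w(S)\le C\log(2t/\delta)$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $z=\max(z_0,2t/\delta)$ and $L=2\log(2z^5)$. Then $\log(t/\delta)+2\le L\le C\log(2t/\delta)$. We construct $B_j$ so that it is $(\exp_jz)^{-5}$-spread and its complement is always a union of at most $2^jt$ sets $S$ with $w(S)\le16L$. Since $w$ is monotone under inclusion, such a union can be made disjoint.

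Let $B_0$ be the set given by Lemma~\ref{lem:first}. It is $z^{-5}$-spread by part (a). By part (b), each of the $t$ sets $S=\sigma^{-1}(i)\setminus B_0$ has $w(S)\le16L$.

Given $B_j$, couple two copies $B_j'$ and $B_j''$ by Proposition~\ref{prop:boost}, and put $B_{j+1}=B_j'\cap B_j''$. This set is $(\exp_{j+1}z)^{-5}$-spread. Its complement is $(V\setminus B_j')\cup(V\setminus B_j'')$, so the number of sets at most doubles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d$ be the degeneracy of $G$, and put $\delta=1/(pk)$. Suppose that $\PP(\chi(G_p)\le t)\ge\delta$ for some integer $t$ with $1\le t\le pk$. Apply Proposition~\ref{prop:iterate} to $G_p$ with $j=h+2$. The set $B=B_{h+2}$ is $Z^{-5}$-spread, where $Z=\exp_{h+2}(2t/\delta)$.

Since $2t/\delta\ge pk$, we have $Z\ge1/\delta$ and $Z\ge\exp_2(d)$. Also $1/p\le k/2\le k-1\le d$, so
\[
p^{-d}\le e^{d^2}\le\exp_2(d)\le Z.
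\]
Put $F=G[B]$. Every vertex set $T$ spans at most $d|T|$ edges of $G$. So for nonempty $T$,
\[
\E\bigl[\one_{\{T\subseteq B\}}\,p^{-e_F(T)}\bigr]\le(Z^{-5}p^{-d})^{|T|}\le Z^{-4}\le\delta.
\]
By Lemma~\ref{lem:fourier}, there is an outcome with $\chi(G[B])\le2t$.

For this outcome, $V(G)\setminus B$ splits into at most $2^{h+2}t$ sets $S$ with $w(S)\le C\log(2t/\delta)$. Every edge of $G$ has $q_{uv}\ge p$, so $G[S]$ has degeneracy at most $w(S)/p$. Since $2t/\delta\le(pk)^3$, we conclude that
\begin{equation}\label{eq:final}
k\le2t+2^{h+2}t\Bigl(1+\frac{C\log(2t/\delta)}p\Bigr)\le C_1\,2^h\,\frac{t\log(pk)}p
\end{equation}
for an absolute constant $C_1$.

Choose $c<\min(1/C_1,\log2)$, and put $x=c\,2^{-h}pk/\log(pk)$, so that $x\le pk$. If $x<1$, there is nothing to prove. Otherwise $t=\lfloor x\rfloor$ violates \eqref{eq:final}. Hence $\PP(\chi(G_p)\le x)<1/(pk)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inhom}]
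Suppose that $\PP(\chi(\GG)\le t)\ge1/W$ for some integer $t$ with $1\le t\le W$. Apply Proposition~\ref{prop:iterate} with $\delta=1/W$ and $j=h$. Then
\[
\E|B_h|\le|V|\,(\exp_h(2tW))^{-5}<1,
\]
so $B_h$ is empty for some outcome. The resulting partition of $V$ shows that
\[
W\le2^ht\bigl(1+C\log(2tW)\bigr)\le C_2\,2^ht\log W
\]
for an absolute constant $C_2$. Conclude as in the previous proof, with $W$ in place of $pk$.
\end{proof}

\section{The remaining factor}\label{sec:limit}

Iterating Proposition~\ref{prop:boost} shows that a sufficiently spread random subset of an $n$-element set has $O(2^{\log^*n})$ values with empty intersection. If a bounded number always sufficed, our proof would give \eqref{eq:bukh} for all graphs. The following construction shows that a bounded number does not suffice. It iterates the example of a spread intersecting family in \cite{ALWZ}.

Fix $0<\theta<1$. For each $r$ we construct a $\theta$-spread set any $r$ of whose values have a common point. For $r=1$, take a uniformly random singleton in a set of size $\lceil2/\theta\rceil$. Suppose that $B\subseteq X$ is a $\theta'$-spread example for $r$. Take $N=\lceil4^r(\theta')^{-|X|}\rceil$ disjoint copies of $X$. Choose an independent copy of $B$ in each, and add the whole of one uniformly chosen copy of $X$.

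Given $r+1$ values of the new set, the last $r$ have a common point in the copy of $X$ that the first contains in full. A fixed set $T$ is contained in the new set with probability at most
\[
(\theta')^{|T|}\Bigl(1+\frac{|T|(\theta')^{-|X|}}{N}\Bigr)\le\bigl((1+4^{-r})\theta'\bigr)^{|T|}.
\]
Since $\prod_{r\ge1}(1+4^{-r})<2$, all these sets are $\theta$-spread. The ground set grows by one exponential at each step, so $r=\Omega_\theta(\log^*n)$.

This is a limitation of arguments that use only the spread of the uncoloured set. It is not a counterexample to \eqref{eq:bukh}.

\end{document}
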